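\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\title{CATENOIDS AND THE L\'OPEZ--ROS THEOREM IN SEMIDIRECT PRODUCTS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We extend the L\'opez--Ros theorem to every unimodular metric semidirect product. Each of these spaces contains a one-parameter family of catenoids, and the horizontal planes and the catenoids are the only properly embedded minimal surfaces of genus zero with finitely many regular ends. In particular, this holds in the Heisenberg space, in Sol$_3$ and in $\widetilde{\rm E}(2)$, with any left invariant metric.
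\end{abstract}

\section{Introduction}

In this paper we classify the embedded minimal surfaces of genus zero with finitely many regular ends in the semidirect products $\R^2\rtimes_A\R$ with ${\rm tr}(A)=0$. An end is called regular if it is a graph over an exterior domain of $\R^2$, its tangent planes become horizontal, and it is conformally a punctured disk where the differential of the height has at most a simple pole. When $A=0$, these are exactly the embedded ends of finite total curvature in $\R^3$ with vertical limit normal.

L\'opez and Ros \cite{LR} proved that the plane and the catenoid are the only complete embedded minimal surfaces in $\R^3$ with genus zero and finite total curvature. P\'erez and Ros \cite{PR} replaced the assumption on the genus by the vanishing of the horizontal flux.

In the other semidirect products, analogues of several classical examples are known. Menezes \cite{M} obtained doubly and singly periodic Scherk surfaces when $A$ is antidiagonal; see also Ramos \cite{Ra}. Daniel and Hauswirth \cite{DH} found catenoids in the Heisenberg space, and Desmonts \cite{De} found catenoids in Sol$_3$ with its standard metric. The uniqueness results that we know of for complete minimal surfaces are of a different nature. They concern surfaces in a half-space \cite{DH,DMR}, entire graphs \cite{FM}, or stable surfaces, as in the recent work of Manzano \cite{Ma}.

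Our first result (Theorem \ref{th-cat}) is the existence of a catenoid $\mathcal C_\kappa$ for every trace-free matrix $A$ and every $\kappa>0$ with $\kappa^2+\det A>0$. Next we show that a regular end is asymptotic to a plane or to one of these catenoids, and that the catenoids are the only immersed minimal annuli with two regular ends (Theorem \ref{th-ann}). The last section contains the main result (Theorem \ref{th-main}):

\begin{quote}
\emph{A connected properly embedded minimal surface of finite topology with regular ends, which has genus zero or, more generally, zero horizontal flux, is a horizontal plane or a catenoid.}
\end{quote}

Some condition on the ends is needed, since the rotational catenoids of the Heisenberg space are embedded annuli which do not belong to our family. We do not address the question of whether regularity follows from weaker conditions.

The proof has two main ingredients. The first is that the horizontal projection of a minimal surface splits locally as a sum $p^++p^-$, and $\lambda p^++\lambda^{-1}p^-$ is the projection of another minimal surface with the same height function. In $\R^3$ this is the deformation of L\'opez and Ros, and Section \ref{sec-main} follows their strategy. In the Heisenberg space and in the standard Sol$_3$ it is implicit in the Weierstrass representations of Daniel \cite{Da} and of Inoguchi and Lee \cite{IL}.

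The second ingredient replaces the Laurent expansions used in $\R^3$. Here the data are not meromorphic, and the equations stay nonlinear at infinity. We attach to each catenoid a function of the height and of the Gauss map which satisfies the maximum principle on every minimal surface, away from its horizontal tangent planes. These functions give both the behavior of the ends and the uniqueness of the catenoids.

\section{Preliminary Results}

Throughout the paper ${\rm tr}(A)=0$, and $X=\R^2\rtimes_A\R$ has the product $(p_1,z_1)*(p_2,z_2)=(p_1+e^{z_1A}p_2,z_1+z_2)$ and the canonical left invariant metric
\[
|e^{-zA}dp|^2+dz^2 .
\]
These spaces are $\R^3$, the Heisenberg space, Sol$_3$ and $\widetilde{\rm E}(2)$, with all their left invariant metrics \cite{MP}. The planes $\{z=\mbox{constant}\}$ are minimal, and we call them horizontal. (In the Heisenberg space they are usually called vertical planes.) All surfaces are connected and without boundary, except for representatives of ends.

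We identify $\R^2$ with $\C$ and write $A\xi=i\beta\xi+\gamma\bar\xi$, with $\beta\in\R$ and $\gamma\in\C$. Then $\det A=\beta^2-|\gamma|^2$ and $ie^{-zA^T}=e^{zA}i$. If $\kappa_0=\sqrt{\max\{0,-\det A\}}$, we have
\begin{equation}\label{eq-norm}
e^{\kappa_0|z|}\le\|e^{zA}\|\le C(1+|z|)e^{\kappa_0|z|}.
\end{equation}
The letters $C$ and $\delta$ denote positive constants which may change from line to line.

Let $\psi=(p,z):\Sigma\to X$ be a smooth map from a Riemann surface, and let $w=s+it$ be a holomorphic coordinate, so that $*ds=dt$. We split the complex valued form $\eta=e^{-zA}dp$ by type:
\[
\eta=\eta^++\eta^-,\qquad \eta^+=a\,dw,\qquad \eta^-=\bar b\,d\bar w .
\]

\begin{proposition}\label{prop-rep}
The map $\psi$ is a conformal minimal immersion if and only if both forms $e^{zA}\eta^\pm$ are closed and
\begin{equation}\label{eq-rep}
ab+z_w^2=0,\qquad z_{w\bar w}=-\re(\bar\gamma a\bar b),\qquad |a|+|b|>0 .
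\end{equation}
\end{proposition}

\begin{proof}
The first equation is the conformality of $\psi$, and then the induced metric is $(|a|+|b|)^2|dw|^2$. A conformal immersion is minimal if and only if it is critical for $\int|e^{-zA}dp|^2+|dz|^2$.

Varying $p$, we find that $e^{-zA^T}{*\eta}$ must be closed. Now
\[
ie^{-zA^T}{*\eta}=e^{zA}(i{*\eta})=e^{zA}(\eta^+-\eta^-),
\]
while $e^{zA}(\eta^++\eta^-)=dp$ is always closed. Varying $z$, and using $\langle\xi,A\xi\rangle=\re(\bar\gamma\xi^2)$ for $\xi=\eta(\partial_s)=a+\bar b$ and $\xi=\eta(\partial_t)=i(a-\bar b)$, we find the second equation.
\end{proof}

The periods of $e^{-zA^T}{*\eta}$ are the fluxes of the Killing fields $\partial_x,\partial_y$, where $p=(x,y)$. We say that $\psi$ has \emph{zero horizontal flux} if they all vanish. Equivalently, $p=p^++p^-$ with $dp^\pm=e^{zA}\eta^\pm$. The conditions in Proposition \ref{prop-rep} are invariant under $(a,b)\mapsto(\lambda a,\lambda^{-1}b)$, so in this case
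\begin{equation}\label{eq-def}
\psi_\lambda=(\lambda p^++\lambda^{-1}p^-,\,z),\qquad\lambda>0,
\end{equation}
is a family of conformal minimal immersions of $\Sigma$.

The closedness of $e^{zA}\eta^\pm$ reads
\begin{equation}\label{eq-ab}
a_{\bar w}=-i\beta z_{\bar w}a+\gamma z_w\bar a,\qquad b_{\bar w}=i\beta z_{\bar w}b+\bar\gamma z_w\bar b .
\end{equation}
Hence each of the functions $f=a,b,z_w$ satisfies $|f_{\bar w}|\le C|z_w||f|$. By the similarity principle \cite{V}, it is locally a holomorphic function times a continuous function without zeros. Suppose that $z$ is not constant. Then its critical points are isolated, and where $z_w$ vanishes to order $k$, one of $a,b$ vanishes to order $2k$ and the other does not vanish.

Away from these points we define $g=e^{u+i\varphi}$ by $a=gz_w$, $b=-z_w/g$. Then
\begin{equation}\label{eq-eta}
\eta^\pm=\pm\tfrac12e^{\pm u}e^{i\varphi}(dz\pm i{*dz}),
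\end{equation}
and the unit normal is $(-e^{i\varphi}/\cosh u,\tanh u)$ in the canonical left invariant frame. Left translations preserve $u$ and $\varphi$. The deformation (\ref{eq-def}) adds $\log\lambda$ to $u$. Reversing the orientation of $\Sigma$ exchanges $\eta^+$ and $\eta^-$, and changes $(u,\varphi)$ into $(-u,\varphi+\pi)$.

Consider the $\pi$-periodic function $m(\varphi)=\beta-\im(\gamma e^{-2i\varphi})$. Where $z_w\ne0$, substitution shows that (\ref{eq-rep}) and (\ref{eq-ab}) are equivalent to
\begin{equation}\label{eq-cr}
(\log g)_{\bar w}=-i\,m(\varphi)z_{\bar w},\qquad(\log z_w)_{\bar w}=\tfrac12m'(\varphi)z_{\bar w},
\end{equation}
or, in real form,
\begin{equation}\label{eq-sys}
{*du}=d\varphi+m(\varphi)\,dz,\qquad\Delta z=\tfrac12m'(\varphi)|\nabla z|^2 .
\end{equation}
Here and below $\nabla$ and $\Delta$ refer to the metric $|dw|^2$. The first equation gives
\begin{equation}\label{eq-lap}
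d{*du}=m'\,{*du}\wedge dz,\qquad\Delta\varphi=-m'\langle\nabla\varphi,\nabla z\rangle-m\Delta z .
\end{equation}
In particular, $z$ and $u$ satisfy the strong maximum principle. A direct differentiation using (\ref{eq-sys}) and (\ref{eq-lap}) also shows that
\[
Q=z_w(2\varphi_w+mz_w)
\]
is holomorphic. For holomorphic quadratic differentials in the Heisenberg space and in Sol$_3$, see \cite{AR,IL}.

We finish with two standard facts about the half-cylinder $E=[0,\infty)\times\R/2\pi\mathbb Z$, with $w=s+it$. We denote by $S_s$ the circle $\{s\}\times\R/2\pi\mathbb Z$.

\begin{lemma}\label{lem-sim}
Let $f\not\equiv0$ be smooth and bounded on $E$, with $|f_{\bar w}|\le B|f|$ for a bounded function $B$. Then $f$ has no zeros for $s$ large. If $k$ is its winding number along $S_s$, the $C^{1/2}$ seminorm of $\log f-kw$ on $[s,s+1]\times\R/2\pi\mathbb Z$ stays bounded as $s\to\infty$, and it tends to zero if $B$ does.
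\end{lemma}

\begin{proof}
Let $\chi$ be the convolution of $f_{\bar w}/f$ with $1/(\pi(1-e^{-w}))$, which is a fundamental solution of $\partial_{\bar w}$ on the cylinder. This kernel decays exponentially as $s\to-\infty$, and its derivative does so as $s\to\pm\infty$. Therefore $|\chi|\le C(1+s)$, and the seminorms of $\chi$ have the stated behavior. The function $fe^{-\chi}$ is holomorphic and $O(e^{Cs})$, so it is a nonzero constant times $e^{kw}(1+O(e^{-s}))$.
\end{proof}

\begin{lemma}\label{lem-lim}
If $\sigma$ is bounded on $E$ and $|\Delta\sigma|\le C|\nabla\sigma|$, then $\sigma$ has a limit as $s\to\infty$.
\end{lemma}

\begin{proof}
The function solves a linear equation $\Delta\sigma+\langle Y,\nabla\sigma\rangle=0$ with $Y$ bounded. Let $c=\liminf\sigma$ and $\varepsilon>0$. By the Harnack inequality for $\sigma-c+\varepsilon$, we have $\sigma\le c+C\varepsilon$ on a divergent sequence of circles. By the maximum principle the same holds between them.
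\end{proof}

\section{A family of catenoids}

Fix $\kappa>\kappa_0$. Following the separation of variables in \cite{DH,De}, we look for a solution of (\ref{eq-sys}) with
\[
z=s+z_0(t),\qquad u=\kappa s+u_0(t),\qquad\varphi=\varphi(t).
\]
With $\zeta=\dot z_0$, the equations become
\begin{equation}\label{eq-ode}
\dot\varphi=\kappa-m\zeta,\qquad\dot u_0=-m,\qquad\dot\zeta=\tfrac12m'(1+\zeta^2).
\end{equation}

Let $I$ be the open interval of those $\mu\in\R$ for which $\kappa^2+\mu m-m^2>0$ for all $\varphi$. The extreme values $m_\pm=\beta\pm|\gamma|$ of $m$ satisfy $m_+m_-=\det A$. If $m$ does not change sign, $I$ is clearly nonempty. If $m_-<0<m_+$, then $I=(m_+-\kappa^2/m_+,\,m_--\kappa^2/m_-)$, which is nonempty because $\kappa^2>-m_+m_-$. For $\mu\in I$ define the following functions of $\varphi$:
\[
R=\sqrt{\kappa^2+\mu m-m^2},\qquad\zeta=\frac{m-\mu}{\kappa+R}.
\]
They satisfy $\kappa-m\zeta=R$ and $m(1+\zeta^2)-2\kappa\zeta=\mu$. Differentiating the last identity, we get $R\zeta'=\frac12m'(1+\zeta^2)$. So $\dot\varphi=R(\varphi)$ gives a solution of (\ref{eq-ode}), for which $u-\kappa z$ is a function of $\varphi$ with derivative $-(m+\kappa\zeta)/R$.

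\begin{claim}
There is a unique $\mu\in I$ such that $F(\mu)=\displaystyle\int_0^\pi\frac{m+\kappa\zeta}{R}\,d\varphi$ vanishes. It depends smoothly on $\kappa$.
\end{claim}

\begin{proof}
From $\partial_\mu R=m/2R$ and $\partial_\mu\zeta=-1/2R$ we obtain
\[
F'(\mu)=-\int_0^\pi\frac{\kappa^2+m^2}{2R^3}\,d\varphi<0 .
\]
Suppose that $\sup I$ is finite. Then $m_-<0$ and, as $\mu\to\sup I$, the function $R^2$ acquires zeros exactly where $m=m_-$. These zeros have order at least two, and at them $m+\kappa\zeta=m_-+\kappa^2/m_-<0$. Hence $F\to-\infty$. If $\sup I=+\infty$, then $\zeta\to-\infty$ uniformly, because $R=O(\sqrt\mu)$, and again $F$ becomes negative. In the same way, $F$ is positive near $\inf I$.
\end{proof}

With this value of $\mu$, let $U_\kappa$ be the primitive of $-(m+\kappa\zeta)/R$ with $U_\kappa(0)=0$. It is $\pi$-periodic. Using $(z,\varphi)$ as coordinates, our solution descends to the cylinder $\R\times\R/2\pi\mathbb Z$, where
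\begin{equation}\label{eq-model}
u=\kappa z+U_\kappa(\varphi),\qquad{*dz}=\frac{1+\zeta^2}{R}\,d\varphi-\zeta\,dz .
\end{equation}
Conformally, this cylinder is the quotient of the $w$-plane by a translation, and $|\nabla z|$ is bounded.

The closed forms $e^{zA}\eta^\pm$ given by (\ref{eq-eta}) change sign under $\varphi\mapsto\varphi+\pi$. Thus they are exact, and they have unique primitives $p^\pm$ which also change sign. Adding $\tau$ to $z$ multiplies the forms by $e^{\tau(\pm\kappa+A)}$, so
\[
p^\pm=e^{z(\pm\kappa+A)}P_{\pm\kappa}(\varphi),\qquad P_{\pm\kappa}'(\varphi)=e^{\pm U_\kappa}\,\frac{1+\zeta^2}{2R}\,ie^{i\varphi}.
\]
We define the \emph{catenoid} $\mathcal C_\kappa$ to be the image of $(p^++p^-,z)$. For fixed $z$, the tangent vectors of the closed curves $p^+$, $p^-$ and $p^++p^-$ are positive multiples of $e^{zA}(ie^{i\varphi})$. So these curves are strictly convex and symmetric about the origin. In particular, $\mathcal C_\kappa$ is properly embedded.

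From now on $\kappa$ may have either sign, with $|\kappa|>\kappa_0$. We put $U_{-\kappa}=-U_\kappa$, so that for $\kappa<0$ the relation $u=\kappa z+U_\kappa(\varphi)$ holds on $\mathcal C_{|\kappa|}$ with the opposite orientation. We denote by $\widehat P_\kappa(z,\varphi)$ the map $p^+$ of this oriented surface, which is ${\rm sign}(\kappa)\,e^{z(\kappa+A)}P_\kappa(\varphi)$.

The map $\widehat P_\kappa$ is a local diffeomorphism, since $a\ne0$. By (\ref{eq-norm}) it is proper as a map into $\R^2\setminus\{0\}$, and it winds once around the origin. Hence it is a diffeomorphism onto $\R^2\setminus\{0\}$. Let $h_\kappa$ be the $z$-component of its inverse. It satisfies
\begin{equation}\label{eq-h}
h_\kappa(e^{\tau(\kappa+A)}q)=h_\kappa(q)+\tau,\qquad\langle q,\nabla h_\kappa(q)\rangle\ne0 ,
\end{equation}
the second property because its level curves are convex and surround the origin.

We will use repeatedly the following consequence of the theory of coverings: a local diffeomorphism $E\to\R^2$ which tends to infinity, and winds once around the origin along $S_s$ for $s$ large, maps a neighborhood of the end diffeomorphically onto the exterior of a disk. In particular, the two ends of $\mathcal C_\kappa$ are graphs.

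The catenoids give comparison functions on any minimal surface:
\[
\sigma_\kappa=u-\kappa z-U_\kappa(\varphi),\qquad|\kappa|>\kappa_0 .
\]

\begin{proposition}\label{prop-sigma}
On any minimal surface, away from the critical points of $z$, the following hold, with $C=C(A,\kappa)$.
\begin{enumerate}
\item $|\Delta\sigma_\kappa|\le C(|\nabla z|+|\nabla\sigma_\kappa|)|\nabla\sigma_\kappa|$. In particular, $\sigma_\kappa$ satisfies the strong maximum principle.
\item $\big|e^{-z(\kappa+A)}\big(e^{-\sigma_\kappa}e^{zA}\eta^+-d[\widehat P_\kappa(z,\varphi)]\big)\big|\le C|\nabla\sigma_\kappa|$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $\sigma=\sigma_\kappa$ and $U=U_\kappa$. By (\ref{eq-sys}),
\begin{equation}\label{eq-lin}
{*d\varphi}+U'd\varphi+m\,{*dz}+\kappa\,dz=-d\sigma .
\end{equation}
The operator $*+U'$ is invertible, so $d\varphi$ is a linear expression in $dz$ and $d\sigma$ which commutes with rotations of the $w$-plane. By (\ref{eq-sys}) and (\ref{eq-lap}), $\Delta\sigma$ is therefore a rotation invariant quadratic form in $(dz,d\sigma)$, whose coefficients are fixed periodic functions of $\varphi$. The part of this form which does not involve $d\sigma$ must be $B(\varphi)|\nabla z|^2$ for some function $B$. On the catenoid we have $\sigma=0$ and $dz\ne0$, and $\varphi$ takes all values. Hence $B\equiv0$, which proves item 1.

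Equation (\ref{eq-lin}) and its image under $*$ form a linear system for $*dz$ and $*d\varphi$. Its determinant has absolute value $|\kappa-mU'|=(\kappa^2+m^2)/R>0$, where $R$ is the function associated with $|\kappa|$. Thus
\[
{*dz}=B_1(\varphi)\,dz+B_2(\varphi)\,d\varphi+O(|\nabla\sigma|),
\]
where $B_1,B_2$ do not depend on the surface, and so are those of the catenoid. Substituting in (\ref{eq-eta}) we get item 2.
\end{proof}

We summarize the construction.

\begin{theorem}\label{th-cat}
For every trace-free $A$ and every $\kappa>\kappa_0$, the surface $\mathcal C_\kappa\subset\R^2\rtimes_A\R$ is a properly embedded minimal annulus with zero horizontal flux. It meets each horizontal plane in a closed strictly convex curve, and its two ends are regular.
\end{theorem}

\section{Regular ends}

\begin{definition}
An end of a minimal surface in $X$ is \emph{regular} if it has a representative such that:
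\begin{enumerate}
\item it is a graph $z=h(p)$ over the exterior of a Jordan curve in $\R^2$;
\item its unit normal tends to $\pm\partial_z$ in the left invariant frame;
\item it is conformally the half-cylinder $E$, and $z_w$ is bounded.
\end{enumerate}
\end{definition}

When studying a single end we orient it so that the normal tends to $\partial_z$, that is, $|b|/|a|\to0$. We freely replace $E$ by a smaller half-cylinder.

\begin{proposition}\label{prop-ends}
A regular end has zero horizontal flux, and it is of one of the following types.
\begin{enumerate}
\item \emph{Planar:} $h(p)=z_\infty+O(|p|^{-\delta})$. If $z$ is not constant, there is an integer $j\ge2$ such that $d\log a\to dw$ and $d\log z_w\to(1-j)dw$.
\item \emph{Catenoidal:} there are $|\kappa|>\kappa_0$ and $c\in\R$ such that $\sigma_\kappa\to c$ and
\[
h(p)=h_\kappa(e^{-c}p)+O(|p|^{-\delta}).
\]
In this case the winding number of $z_w$ along $S_s$ is zero.
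\end{enumerate}
The deformed ends $\psi_\lambda$ are regular, with the same $z_\infty$ in case 1, and with $(\kappa,c+\log\lambda)$ in place of $(\kappa,c)$ in case 2. The estimates for $h$, and the region where they hold, are locally uniform in $\lambda$.
\end{proposition}

We call $z_\infty$, or $(\kappa,c)$, the \emph{asymptotic data} of the end.

\begin{proof}
We may assume that $z$ is not constant. Lemma \ref{lem-sim} applies to $z_w$ and to $1/g=z_w/a$, so they have no zeros. By (\ref{eq-cr}) and the Schauder estimates, all derivatives of positive order of $\log g$ and $\log z_w$ are bounded. In particular, $u$ and $z$ have bounded oscillation on the circles $S_s$, and $Q$ is bounded. Hence $Q=Q_0+O(e^{-s})$ for a constant $Q_0$.

Let $j$ and $l$ be the winding numbers of $g$ and $z_w$. The curve $p(S_s)$ is a positively oriented Jordan curve with tangent vector $e^{zA}i(a-\bar b)$. So $a$ has winding number one, that is, $j+l=1$.

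\medskip
\emph{Step 1. If $z_w\to0$, then $l\le-1$.} By Lemma \ref{lem-sim}, $d\log g\to j\,dw$ and $d\log z_w\to l\,dw$. Thus $|z_w|=e^{(l+o(1))s}$ and $l\le0$. If $l=0$, then $j=1$ and $|Q|=(1+o(1))|z_w|$. This tends to zero more slowly than any exponential, which is impossible.

\medskip
\emph{Step 2. Bounded height.} If $z$ is bounded, it has a limit $z_\infty$ by Lemma \ref{lem-lim}, and so $z_w\to0$. By Step 1, $j\ge2$, $d\log a\to dw$, and both $z-z_\infty$ and $b=-z_w^2/a$ decay exponentially. Hence $e^{zA}\eta^-$ has no period. Integrating, the projection $p_\lambda$ of $\psi_\lambda$ is
\[
p_\lambda=\lambda e^{z_\infty A}a+o(|a|).
\]
This map tends to infinity and winds once around the origin, and it is a local diffeomorphism for $s$ large. All the assertions about planar ends follow.

\medskip
\emph{Step 3. Unbounded height grows linearly.} Now let $z$ be unbounded. By the maximum principle and the bound on the oscillation, $z\to+\infty$ or $z\to-\infty$. Far level sets of $z$ are then closed embedded curves homotopic to $S_s$, so $l=0$ and $j=1$.

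Suppose that $Q_0=0$. Take a limit of $(z-z(s_n,0),\varphi)$ under translations by $s_n\to\infty$. In the limit, $z_w$ is either identically zero or nowhere zero. In the second case $Q=0$ gives $2\,d\varphi+m(\varphi)\,dz=0$. Along a circle, $\varphi$ is then obtained from its initial value by following the flow of $-m/2$ for the time $z(t)-z(0)$. So it returns to its initial value, contradicting $j=1$. Thus $z_w\to0$, which contradicts Step 1.

Therefore $Q_0\ne0$, and $|z_w|\ge\delta$. Following the gradient lines of $|z|$ we obtain
\begin{equation}\label{eq-drift}
|z(s',t')|-|z(s,t)|\ge\delta(s'-s)-C\qquad\mbox{for }s'\ge s .
\end{equation}

\emph{Step 4. Some $\sigma_\kappa$ is bounded.} Put $\bar z(s)=z(s,0)$ and $\bar u(s)=u(s,0)$. Let $D_s$ be the disk bounded by $p(S_s)$, and let $L_s=e^{-\bar u}e^{-\bar zA}$. On $[s,s+1]\times\R/2\pi\mathbb Z$ the singular values of $d(L_s\circ p)$ lie between two positive constants. So $L_sD_{s+1}$ has bounded diameter and contains a neighborhood of $L_sD_s$ of fixed size.

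It follows that, for $\ell\in\R^2\setminus\{0\}$, the oscillation of $\langle\ell,\cdot\rangle$ on $D_s$ is comparable to $e^{\bar u}|e^{\bar zA^T}\ell|$, and that it is multiplied by at least $1+\delta$ when $s$ increases by one. The constants do not depend on $\ell$. Hence $e^{\bar u}|e^{\bar zA^T}\ell|\ge C^{-1}e^{\delta s}|\ell|$ for all $\ell$, and (\ref{eq-norm}) gives
\[
\bar u(s)\ge\kappa_0|\bar z(s)|+\delta s-C .
\]
Since $\bar u\le Cs$ and $|\bar z|$ is comparable to $s$, the quotient $\kappa(s)=\bar u(s)/\bar z(s)$ stays in a compact subset of $\{|\kappa|>\kappa_0\}$ for $s$ large. The function $\sigma_{\kappa(s)}$ is bounded on $S_0\cup S_s$ independently of $s$. By Proposition \ref{prop-sigma}, the same bound holds between these circles. So if $\kappa$ is a limit point of $\kappa(s)$, then $\sigma=\sigma_\kappa$ is bounded on $E$. By Lemma \ref{lem-lim} it has a limit $c$. Note that $\kappa z\to+\infty$.

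\medskip
\emph{Step 5. The convergence is exponential.} We claim that, for every $s$,
\begin{equation}\label{eq-cross}
\min_{S_s}\sigma\le c\le\max_{S_s}\sigma .
\end{equation}
If $\min_{S_s}\sigma>c$, choose $s'>s$ with $\max_{S_{s'}}\sigma<\min_{S_s}\sigma$. This inequality persists for $\sigma_{\kappa'}$ when $\kappa'$ is close to $\kappa$. If also $|\kappa'|<|\kappa|$, then $\sigma_{\kappa'}\to+\infty$. So $\sigma_{\kappa'}$ has an interior minimum beyond $S_s$, a contradiction. The other inequality is proved in the same way, with $|\kappa'|>|\kappa|$.

Let $M(s)=\max_{S_s}\sigma-c\ge0$. The function $M(s)+c-\sigma$ is nonnegative beyond $S_s$, and by (\ref{eq-cross}) it is at least $M(s)$ at some point of $S_{s+1}$. The Harnack inequality gives $M(s+1)\le(1-\delta)M(s)$. The same applies to $c-\min_{S_s}\sigma$. With the interior gradient estimate, we get $|\sigma-c|+|\nabla\sigma|=O(e^{-\delta s})$.

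\medskip
\emph{Step 6. Integration.} We have $|e^{zA}\eta^-|\le C\|e^{zA}\|e^{-\kappa z}\to0$, so the horizontal flux is zero. By Step 5 and item 2 of Proposition \ref{prop-sigma},
\[
e^{-z(\kappa+A)}\,d\big[p_\lambda-\lambda e^c\widehat P_\kappa(z,\varphi)\big]=O(e^{-\delta s}).
\]
By (\ref{eq-norm}) and (\ref{eq-drift}), $\|e^{-(z(s',t)-z(s,t))(\kappa+A)}\|\le Ce^{-\delta(s'-s)}$ for $s'\ge s$. So integration in $s$ yields
\[
p_\lambda=\lambda e^c\,e^{z(\kappa+A)}\big(\widehat P_\kappa(0,\varphi)+O(e^{-\delta s})\big),
\]
locally uniformly in $\lambda$. Hence $p_\lambda$ tends to infinity and winds once around the origin, and the end of $\psi_\lambda$ is a graph. By (\ref{eq-h}), $h_\kappa(\lambda^{-1}e^{-c}p_\lambda)=z+O(e^{-\delta s})$. Since $|p_\lambda|\le e^{Cs}$, the proof is complete.
\end{proof}

Next we need a maximum principle at infinity. In $\R^3$ it is due to Langevin and Rosenberg \cite{LaR}.

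\begin{proposition}\label{prop-mpi}
Two disjoint regular ends have different asymptotic data.
\end{proposition}

\begin{proof}
Suppose that the graphs of $h_1>h_2$ have the same data. Let $t_\tau=z_\infty$ in the planar case and $t_\tau=\tau/\kappa$ in the catenoidal case. Define
\[
M_\tau=e^\tau e^{t_\tau A},\qquad h_i^\tau(q)=h_i(M_\tau q)-t_\tau .
\]
The area of a graph is $\int(1+|e^{hA^T}\nabla h|^2)^{1/2}dp$. So the $h_i^\tau$ are critical points of
\[
\int e^{2\tau}\Big(\sqrt{1+e^{-2\tau}|e^{hA^T}\nabla h|^2}-1\Big)dq ,
\]
and as $\tau\to\infty$ this functional tends to $\mathcal E(h)=\frac12\int|e^{hA^T}\nabla h|^2dq$.

By Proposition \ref{prop-ends} and (\ref{eq-h}), both $h_i^\tau$ converge on compact subsets of $\R^2\setminus\{0\}$ to $h_0=0$ or to $h_0(q)=h_\kappa(e^{-c}q)$. The convergence is smooth, by the derivative bounds at the beginning of the previous proof. The difference $v^\tau=h_1^\tau-h_2^\tau>0$ solves a linear elliptic equation whose coefficients converge to those of the Jacobi equation of $\mathcal E$ at $h_0$. The latter has the form
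\[
{\rm div}(G\nabla v)+Vv=0,\qquad G=e^{h_0A}e^{h_0A^T}.
\]
Fix $q_0\ne0$. By the Harnack inequality, every sequence $v^\tau/v^\tau(q_0)$ with $\tau\to\infty$ has a subsequence converging to a positive solution $v$ on $\R^2\setminus\{0\}$.

We know another positive solution $v_0$. In the planar case $v_0=1$. In the catenoidal case $v_0=|\langle q,\nabla h_0\rangle|$, since $\mathcal E$ is invariant under dilations of the plane. Then $f=v/v_0$ is a positive solution of ${\rm div}(v_0^2G\nabla f)=0$. The Dirichlet form $\int v_0^2\langle G\nabla f,\nabla f\rangle dq$ is invariant under the flow $M_0^{-1}M_\tau$. This flow identifies $\R^2\setminus\{0\}$ with a cylinder on which it acts by translations. So the form is comparable to that of a flat cylinder, hence parabolic, and $f$ is constant.

Since $v_0$ is invariant under the flow, we conclude that
\[
\frac{(h_1-h_2)(M_{\tau+1}q_0)}{(h_1-h_2)(M_\tau q_0)}\longrightarrow1 .
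\]
But $(h_1-h_2)(M_\tau q_0)=O(e^{-\delta\tau})$ by Proposition \ref{prop-ends}, a contradiction.
\end{proof}

We can now characterize the catenoids among annuli.

\begin{theorem}\label{th-ann}
An immersed minimal annulus in $X$ with two regular ends is a left translate of some $\mathcal C_\kappa$.
\end{theorem}

\begin{proof}
The annulus is conformally the cylinder $\R\times\R/2\pi\mathbb Z$. The height is not constant, since an annulus does not cover a plane. By the argument principle, the number of zeros of $z_w$ is the sum of the winding numbers $l$ of the two ends, each computed in its own half-cylinder. We saw that $l=0$ at a catenoidal end and $l<0$ at a planar end. So both ends are catenoidal and $z$ has no critical points. In particular, $u$ and the $\sigma_\kappa$ are defined everywhere.

By the maximum principle, each of the functions $z$ and $u$ tends to $+\infty$ at one end and to $-\infty$ at the other. Choose the orientation so that both tend to $+\infty$ at the same end. Then there are $\kappa_1,\kappa_2>\kappa_0$ such that $\sigma_{\kappa_1}\to c_1$ as $z\to+\infty$ and $\sigma_{\kappa_2}\to c_2$ as $z\to-\infty$.

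If $\kappa$ lies strictly between $\kappa_1$ and $\kappa_2$, then $\sigma_\kappa$ has the same infinite limit at both ends, contradicting the maximum principle. Hence $\kappa_1=\kappa_2=\kappa$. The proof of (\ref{eq-cross}) for the top end applies to every circle of the cylinder. Letting the circle tend to the bottom end, we get $c_1=c_2$, and so $\sigma_\kappa$ is constant.

After a left translation, $\sigma_\kappa=0$. Then (\ref{eq-model}) holds, by the proof of Proposition \ref{prop-sigma}. By (\ref{eq-eta}), the immersion is the composition of $(z,\varphi)$ with the parametrization of $\mathcal C_\kappa$, up to a horizontal translation. Finally, $(z,\varphi)$ is a proper local diffeomorphism of degree $j=1$.
\end{proof}

\section{Embedded minimal surfaces of genus zero}\label{sec-main}

Throughout this section, $\psi:\Sigma\to X$ is a proper minimal embedding of a surface of finite topology whose ends are regular. We assume that it has zero horizontal flux and that it is not a horizontal plane. The assumption on the flux holds automatically in genus zero. Indeed, the homology is then generated by loops around the ends, and Proposition \ref{prop-ends} applies.

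Consider the family $\psi_\lambda$ in (\ref{eq-def}). By Proposition \ref{prop-ends}, these immersions have regular ends and are proper, locally uniformly in $\lambda$. The numbers $z_\infty$ and $\kappa$ do not depend on $\lambda$. The constant $c$ becomes $c\pm\log\lambda$, according as the normal of $\Sigma$ tends to $\pm\partial_z$ at the end.

\begin{claim}\label{cl-emb}
$\psi_\lambda$ is an embedding for every $\lambda>0$.
\end{claim}

\begin{proof}
Let $\Lambda$ be the set of $\lambda$ for which $\psi_\lambda$ is injective. It contains $1$.

We first show that $\Lambda$ is open. If $\lambda_0\in\Lambda$, the ends of $\psi_{\lambda_0}$ have pairwise different data, by Proposition \ref{prop-mpi}. Two ends with different data have a vertical separation bounded away from zero near infinity. This is clear unless both are catenoidal with $\kappa,\kappa'$ of the same sign. If $\kappa\ne\kappa'$, it holds because $|e^{-zA}p|$ is comparable to $e^{\kappa z}$ on one end and to $e^{\kappa'z}$ on the other. If $\kappa=\kappa'$ and $c\ne c'$, it follows from (\ref{eq-h}).

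The separation is uniform for $\lambda$ near $\lambda_0$. So double points of $\psi_{\lambda_n}$, with $\lambda_n\to\lambda_0$, would stay in a compact subset of $\Sigma$. This is impossible because $\psi_{\lambda_0}$ is an embedding.

Now let $\lambda_0>0$ be in the closure of $\Lambda$. Two distinct germs of minimal surfaces through a point intersect transversally at nearby points, and such intersections persist under perturbation. So all the sheets of $\psi_{\lambda_0}$ through a point coincide, and $\psi_{\lambda_0}$ is a finite covering of a properly embedded surface. This surface is two-sided, since $X$ is simply connected.

Each end of $\psi_{\lambda_0}$ is embedded. So if the covering had more than one sheet, two different ends of $\Sigma$ would have the same image and the same normal. Their data would then agree for all $\lambda$, contradicting Proposition \ref{prop-mpi} at $\lambda=1$. Thus $\Lambda$ is also closed.
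\end{proof}

\begin{claim}\label{cl-blow}
The function $z$ has no critical points, and $\Sigma$ has no planar ends.
\end{claim}

\begin{proof}
In each case we choose points $w_n$, parameters $\lambda_n$ and scales $r_n\to0$. We move $\psi_{\lambda_n}(w_n)$ to the origin by a left translation, which does not change $\eta$ or $dz$, and we divide the coordinates $(p,z)$ by $r_n$. If $r_n^{-1}(\lambda_n\eta^+,\lambda_n^{-1}\eta^-,dz)$ converges locally uniformly, then these maps converge in $C^1$ to the minimal immersion in $\R^3$ defined by the limit forms.

Suppose that $z_w$ has a zero of order $k\ge1$ at $w=0$. Reversing the orientation if necessary, we have
\[
a\sim a_0w^{2k},\qquad b\sim b_0,\qquad z_w\sim c_0w^k,
\]
with nonzero constants. Take $w_n=0$, $w=\varepsilon_n\xi$, $\lambda_n=\varepsilon_n^{-k}$ and $r_n=\varepsilon_n^{k+1}$, where $\varepsilon_n\to0$. The limit is defined on $\C$ by $(a,b,z_\xi)=(a_0\xi^{2k},b_0,c_0\xi^k)$, and it is an Enneper surface.

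Suppose instead that $\Sigma$ has a planar end, oriented as in Proposition \ref{prop-ends}. Take $w_n=s_n\to\infty$, $\lambda_n=1/|g(w_n)|$ and $r_n=|z_w(w_n)|$. In the coordinate $w-w_n$, a subsequence converges on the whole cylinder to the immersion with
\[
(a,b,z_w)=(a_0e^w,\,b_0e^{(1-2j)w},\,c_0e^{(1-j)w}),\qquad j\ge2,
\]
again with nonzero constants. Here we put $\xi=e^{-w}$.

In both cases, near $\xi=\infty$ the limit is a multigraph with $d$ sheets, and its height is, up to a constant, the real part of a nonzero multiple of $\xi^r$. The pair $(d,r)$ is $(2k+1,k+1)$ in the first case and $(2j-1,j-1)$ in the second. Since $0<r<d$, consecutive sheets cross transversally. So $\psi_{\lambda_n}$ is not injective for $n$ large, contradicting Claim \ref{cl-emb}.
\end{proof}

By Claim \ref{cl-blow} all the ends are catenoidal, so $z:\Sigma\to\R$ is a proper function without critical points. Therefore $\Sigma$ is an annulus, and Theorem \ref{th-ann} applies. We have proved the main result.

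\begin{theorem}\label{th-main}
Let ${\rm tr}(A)=0$, and let $\Sigma\subset\R^2\rtimes_A\R$ be a connected properly embedded minimal surface of finite topology whose ends are regular. If $\Sigma$ has genus zero or, more generally, zero horizontal flux, then $\Sigma$ is a horizontal plane or a left translate of a catenoid $\mathcal C_\kappa$, with $\kappa>0$ and $\kappa^2+\det A>0$.
\end{theorem}

\end{document}
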